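\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1:}}

\title{Anosov Reeb flows in dimension at least seven are geodesic flows of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $2n+1\geq 7$ with an Anosov Reeb flow. We prove that $\pi_1(M)$ is Gromov hyperbolic with boundary $S^n$, and that the flow is orbit equivalent to the geodesic flow of this group. No smoothness or pinching of the invariant foliations is assumed. It follows that no closed orbit is contractible, that $M$ is neither simply connected nor aspherical, and that $\pi_1(M)$ determines the flow up to orbit equivalence.
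\end{abstract}

\section{Introduction}

Klingenberg \cite{Kl} showed that a manifold with Anosov geodesic flow shares the basic topological features of a negatively curved one. Its fundamental group grows exponentially, and its closed geodesics are not contractible. Alves \cite{A} used the corresponding properties of Anosov flows on 3-manifolds to prove that one Anosov Reeb flow on a contact 3-manifold forces positive entropy for all the others. He conjectured that the same holds in higher dimensions.

His argument needs to know how the closed orbits of an Anosov Reeb flow sit in the fundamental group. In this paper we determine the entire orbit structure of such flows in every dimension $\geq 7$.

\subsection{Basic notions}

\subsubsection{Anosov Reeb flows}
Throughout, $M$ is a closed connected manifold of dimension $2n+1$, $\alpha_0$ is a smooth contact form on $M$, and $\phi^t$ is its Reeb flow. The flow is \emph{Anosov} if $\ker\alpha_0$ is the sum of invariant subbundles $E_S$ and $E_U$ which are exponentially contracted in forward and in backward time, respectively. These bundles are continuous and Lagrangian for $d\alpha_0$. We write $V_x$ and $W_x$ for the strong stable and strong unstable leaves through $x$, and call them simply stable and unstable leaves. They are smooth copies of $\R^n$, and their saturations by the flow are the \emph{weak} leaves. An \emph{orbit equivalence} is a homeomorphism taking oriented orbits to oriented orbits.

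\subsubsection{Hyperbolic groups}
For a hyperbolic group $\Gamma$, let $\partial^2\Gamma$ be the space of ordered pairs of distinct points of the boundary $\partial\Gamma$. Gromov's geodesic flow of $\Gamma$ \cite{Gr} lives on a principal $\R$-bundle over $\partial^2\Gamma$, on which $\Gamma$ acts properly and cocompactly. We recognise hyperbolic groups by the following criterion.

\begin{theorem*}[Bowditch \cite{Bo}]
Let $\Gamma$ act by homeomorphisms on a perfect compact metrizable space $S$. If the action on triples of distinct points is properly discontinuous and cocompact, then $\Gamma$ is hyperbolic and $S$ is equivariantly homeomorphic to $\partial\Gamma$.
\end{theorem*}

\subsection{Main results}

\begin{theorem}\label{main}
Suppose that $2n+1\geq7$ and that the Reeb flow of $\alpha_0$ is Anosov. Then $\Gamma=\pi_1(M)$ is hyperbolic and $\partial\Gamma$ is homeomorphic to $S^n$. Moreover, there is a $\Gamma$-equivariant map $\widetilde M\to\partial^2\Gamma$ which is a principal $\R$-bundle for the lifted flow.
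\end{theorem}

The following corollaries have the same hypotheses.

\begin{corollary}\label{c1}
The universal cover $\widetilde M$ is homotopy equivalent to $S^n$, and $\pi_1(M)$ has exponential growth. A free homotopy class contains exactly one closed orbit, possibly multiply covered, if it has infinite order, and none otherwise.
\end{corollary}

In particular, no closed manifold of dimension $\geq7$ which is simply connected, or aspherical, or has $\mathbb Z^2$ in its fundamental group, carries an Anosov Reeb flow.

\begin{corollary}\label{c2}
Two such flows are orbit equivalent if and only if the underlying manifolds have isomorphic fundamental groups.
\end{corollary}

Corollary \ref{c1} is exactly the input required by the method of \cite{A}, so we also obtain the entropy statement conjectured there in these dimensions.

\begin{corollary}\label{c3}
For every smooth $f:M\to(0,\infty)$, the Reeb flow of $f\alpha_0$ has topological entropy at least $h_{top}(\phi)/\max f>0$.
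\end{corollary}

Earlier classification results in higher dimensions assume additional structure. Benoist, Foulon and Labourie \cite{BFL} treat the case where $E_S$ and $E_U$ are smooth, and Sadovskaya \cite{Sa} and Fang \cite{Fa} treat uniformly quasiconformal flows. Macarini and Paternain \cite{MP} obtain obstructions from symplectic homology for fillable contact manifolds. The theorem of Plante and Thurston \cite{PT} on the growth of $\pi_1$ needs a weak foliation of codimension one.

Theorem \ref{main} fails in dimension three, where Foulon and Hasselblatt \cite{FH} constructed Anosov Reeb flows on hyperbolic manifolds. The closest result there is Barbot's theorem \cite{Ba} that such flows are $\R$-covered and skew. Our proof does not cover dimension five. Nor do we claim that $\Gamma$ comes from a negatively curved Riemannian metric.

\medskip
\noindent\textbf{Idea of the proof:} For a geodesic flow, the holonomy from one unstable leaf to another is an inversion: it is defined off one point, where it has a pole. We show that this is always so. First, the contact condition yields a distortion theorem for injective holonomies, in the spirit of Koebe's. Next we slide a continuum $\sigma\subset W_o$ along a continuum $\tau\subset V_o$. The distortion theorem shows that this can fail only through many near-collisions, each involving a small ball in $W_o$ and a small ball in $V_o$. If $\sigma$ and $\tau$ are random, independent and sufficiently spread out, such collisions are rare, as they are for two curves in $\R^3$. Finally we prove that random continua of this kind exist when $n\geq3$.

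Several tools are borrowed. The leaf metrics are Hamenst\"adt's \cite{Ha}. Lemma \ref{grad} rests on the usual estimate for the temporal distance, see \cite{Li}. Proposition \ref{koebe} uses Zalcman's rescaling trick and Pliss's counting of record times. The use of discrete energies, of their duality with random paths, and of their multiplicativity across scales follows the theory of combinatorial modulus \cite{BK,CP}.

\medskip
\noindent\textbf{Structure of the paper:} Section \ref{s2} proves the distortion theorem, and Section \ref{s3} counts near-collisions. Section \ref{s4} produces poles under an analytic hypothesis, which is verified in Section \ref{s5}. Section \ref{s6} contains the proofs of Theorem \ref{main} and its corollaries.

\section{Holonomies and their distortion}\label{s2}

From now on the flow is Anosov and $n\geq3$. The letters $c,C$ denote positive constants which may change from line to line, and $u\asymp v$ means $cv\le u\le Cv$. In Sections \ref{s2} and \ref{s3} they depend only on the flow. The reversed flow is the Reeb flow of $-\alpha_0$, so every statement remains true with stable and unstable exchanged. A \emph{continuum} is a compact connected set with more than one point.

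\subsection{Metrics on the leaves}
After multiplying $\alpha_0$ by a constant, we choose a Riemannian metric for which $\phi^t$ expands $E_U$, and $\phi^{-t}$ expands $E_S$, by at least $e^{2t}$ for $t\geq0$. We scale it so that the leaves have injectivity radius greater than $2$. Let $d_g$ be the Riemannian distance inside leaves. On an unstable leaf put
\[
d(x,y)=\sup_{t\in\R}e^{-t}\min\{1,d_g(\phi^tx,\phi^ty)\}.
\]
This is a metric, and for $x\neq y$ the supremum is attained when $d_g(\phi^tx,\phi^ty)=1$. On stable leaves we use the reversed flow. All balls and diameters refer to $d$. We write $B^u$ and $B^s$ when the leaf needs to be specified.

The map $\phi^t$ multiplies $d$ by $e^t$ on unstable leaves and by $e^{-t}$ on stable leaves. We have $d_g\le d^2$ when $d\le1$. The flow carries any closed ball to a Riemannian unit ball. Hence closed balls are smooth discs, with connected boundary and connected complement. By compactness of $M$ there is $N\geq3$ such that
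\begin{equation}\label{doubling}
\text{a ball of radius $R$ is covered by $C(R/r)^N$ balls of radius $r\le R$.}
\end{equation}
We often use that if finitely many sets cover a connected set, then its diameter is at most the sum of their diameters. The same holds for the oscillation of a continuous function.

\subsection{Holonomies and rectangles}

\begin{definition}
A \emph{holonomy} on a connected open subset $A$ of an unstable leaf is a continuous map $h$ from $A$ to an unstable leaf, together with a continuous function $\Delta:A\to\R$, such that $\phi^{-\Delta(x)}h(x)\in V_x$ and the \emph{width} $w(x)=d(x,\phi^{-\Delta(x)}h(x))$ is locally bounded.
\end{definition}

Flowing forward and using the local product structure, one sees that $h$ is a local homeomorphism, that $w$ is continuous, and that $(h,\Delta)$ is determined on $A$ by its value at one point. Compositions and local inverses of holonomies are holonomies. Either $h$ is a time-$t$ map of the flow, or $w$ vanishes nowhere and we call $h$ \emph{nontrivial}.

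\begin{definition}
Let $A\subset W_o$ and $B\subset V_o$ be connected open sets containing $o$. We call $A\times B$ a \emph{rectangle} based at $o$ if there are continuous maps $X,Y:A\times B\to M$ and $\Delta:A\times B\to\R$ such that
\[
X(a,b)\in V_a,\qquad Y(a,b)=\phi^{\Delta(a,b)}X(a,b)\in W_b,
\]
the distances $d(a,X(a,b))$ and $d(b,Y(a,b))$ are locally bounded, $X(a,o)=a$, $X(o,b)=b$, and $\Delta(a,o)=\Delta(o,b)=0$.
\end{definition}

Then $Y_b=Y(\cdot,b)$ is a holonomy, and $X_a=X(a,\cdot)$ is a holonomy of the reversed flow. Both have time function $\Delta$. In particular $X,Y,\Delta$ are unique. The germ of $Y_b$ at $o$ makes sense for every $b\in V_o$.

The local product structure and scaling by the flow give $\epsilon\in(0,1)$ with the following property.
\begin{itemize}
\item[(L)] If $\rho\rho'\le10\epsilon$, then $B^u(o,\rho)\times B^s(o,\rho')$ is a rectangle. On it $|\Delta|\le\frac12$, and the maps $X_a,Y_b$ are $C$-bi-Lipschitz.
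\end{itemize}
For the last assertion take $\rho=\rho'$. The forward orbits of $a$ and $Y_b(a)$ stay close, so the times at which a pair of points and its image reach distance one differ by a bounded amount.

For $b,b'$ close in one stable leaf, let $g_{bb'}$ be the map $Y_{b'}$ given by (L) at the base point $b$. It is defined on any given bounded subset of $W_b$ once $b'$ is close enough to $b$. In any rectangle, $Y_{b'}=g_{bb'}\circ Y_b$ on a given compact subset of $A$ for $b'$ near $b$. Thus the set of $b$ with $Y_b(a)=Y_b(a')$ is open and closed. As $Y_o$ is the identity, \emph{all the maps $Y_b$ and $X_a$ of a rectangle are injective}.

For a nontrivial holonomy put
\[
r(x)=\epsilon/w(x),\qquad r'(x)=e^{\Delta(x)}r(x),
\]
and call $B(x,r(x))$ the \emph{box} at $x$. From (L) and invariance of domain we get:
\begin{itemize}
\item[(B)] The germ of $h$ at $x$ extends to $B(x,2r(x))$. There $|\Delta-\Delta(x)|\le\frac12$, $r\asymp r(x)$, and distances are multiplied by $\asymp e^{\Delta(x)}$. For $t\le r(x)$, the image of $B(x,t)$ contains $B(h(x),ce^{\Delta(x)}t)$.
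\end{itemize}

The contact condition enters through the next lemma.

\begin{lemma}\label{grad}
For a nontrivial holonomy there are points $\psi_\pm(x)$ in the box at $x$, depending continuously on $x$, such that the extension in (B) satisfies $\pm(\Delta(\psi_\pm(x))-\Delta(x))\geq c$.
\end{lemma}
\noindent\textit{Proof:} Let $u\in E_U(x)$ and $s\in E_S(x)$ have small length $\eta$, and let $a,b$ be their images under the exponential maps of the leaves. Consider the small loop through $x,a,X(a,b),Y(a,b),b$ made of four leaf geodesics and an orbit segment. The integral of $\alpha_0$ over it is $\Delta(a,b)$. By uniform continuity of $E_S$ and $E_U$, the four geodesics are $C^1$-close, up to $o(\eta)$, to the sides of the parallelogram spanned by $u,s$ in a chart. Stokes' theorem gives $\Delta(a,b)=d\alpha_0(u,s)+o(\eta^2)$ uniformly.

Fix a small $\eta$. Flow until $x$ and $\phi^{-\Delta(x)}h(x)$ are at Riemannian distance $\eta$, which defines $s$. Let $u$ be the vector of length $\eta$ maximising $\pm d\alpha_0(u,s)$, and flow the resulting point $a$ back. Since $d\alpha_0$ pairs $E_U$ and $E_S$ nondegenerately, this point has the required properties. \qed

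\subsection{The distortion theorem}

\begin{proposition}\label{koebe}
If a nontrivial holonomy is defined and injective on $B(x,\rho)$, then $\rho\le Cr(x)$.
\end{proposition}
\noindent\textit{Proof:} Suppose not. Maximise $w(y)(\rho/2-d(x,y))$ and conjugate by the flow. For arbitrarily large $\Lambda$, this gives an injective holonomy $h$ on a ball $B(o,\Lambda)$ with $r(o)=2$ and $r\geq1$. By (B), $r(y)\le C(1+d(o,y))$ on $B(o,\Lambda/3)$.

Fix a large $D$, and put $R=e^D$ and $\theta=D^{-1/(2N)}$. All boxes used below lie in $B(o,R^C)$, and we take $\Lambda$ much larger than $R^C$. The \emph{$\pm$-chain} of $x$ is the sequence $x_j=\psi_\pm^j(x)$.

\step1 \textit{There is a continuum $\sigma\subset\overline B(o,R)$ of diameter at least $R/2$ on which $\Delta$ is constant and $r\le\theta R$.}

Both chains of $o$ leave $\overline B(o,R)$, because $\Delta$ is bounded there. Since $r(o_j)\le 2C^j$, they need at least $cD$ steps to leave $B(o,R/4)$. Joining consecutive points inside boxes, we get two paths crossing the annulus $\{R/2\le d(o,\cdot)\le R\}$. On one $\Delta-\Delta(o)\geq cD$, and on the other $\Delta-\Delta(o)\le-cD$.

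The points of the annulus where $r\geq\theta R$ are covered by $C\theta^{-N}=C\sqrt D$ boxes. So on these points $\Delta$ omits some value $t$ with $|t-\Delta(o)|<cD$. The set $\{\Delta=t\}$ contains a continuum $\sigma$ crossing the annulus. Otherwise a connected closed hypersurface disjoint from this set would separate the two boundary spheres, which is impossible because it would meet both paths. Composing $h$ with $\phi^{-t}$, we assume $\Delta=0$ on $\sigma$.

\step2 \textit{Chains starting on $\sigma$ merge.}

For the sign $+$, let $(d_1,\rho_1)=(d,r)$ and $(d_2,\rho_2)=(d(h\,\cdot,h\,\cdot),r')$. For the sign $-$, exchange the indices. In both cases $\rho_2(x_j)\geq e^{c_0j}\rho_1(x_j)$ for $x\in\sigma$, where $c_0$ is the constant of Lemma \ref{grad}. Also $d_i(x_j,x_{j+1})\le C\rho_i(x_j)$ and $\rho_i(x_{j+1})\asymp\rho_i(x_j)$.

Put $\eta=c_0/(4N)$. Let $m(x)\geq1$ be the first $j$ with $\rho_2(x_j)\geq Re^{2\eta j}$. We follow chains for at most $J=C_1D$ steps, with $C_1$ a large constant, and write $m(x)>J$ if no such $j$ has occurred by then. For $j\le\min\{m(x),J\}$ we have $\rho_1(x_j)\le CR\min\{e^{-c_0j/2},\theta C^j\}$. Hence there is a constant $\kappa>0$ with
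\begin{equation}\label{short}
\sum_{j\le\min\{m(x),J\}}\rho_1(x_j)\le C\theta^\kappa R.
\end{equation}
We claim: \emph{if $\sigma$ has $d_2$-diameter at most $2R$, then $\{m\le J\}$ is covered by $C\log D$ sets of $d_1$-diameter at most $C\theta^\kappa R$.}

Consider the points with $T\le m(x)<2T$ and $m(x)\le J$. The sequence $\log(\rho_2(x_j)/R)-\eta j$ starts negative, has bounded increments, and is at least $\eta T$ at $j=m(x)$. So at least $cT$ of its terms are nonnegative and exceed all earlier terms. At such a record $j$ we have $\sum_{i\le j}\rho_2(x_i)\le C\rho_2(x_j)$ and $R\le\rho_2(x_j)\le CRe^{4\eta T}$. Thus $x_j$ is within $d_2$-distance $C\rho_2(x_j)$ of a fixed point of $\sigma$.

By (B) and injectivity, the $d_2$-ball of radius $c\rho_2(x_j)$ about $x_j$ lies in the box at $x_j$. Applying \eqref{doubling} to each dyadic range of $\rho_2$, we cover the records of all these chains by $CT$ boxes centred at records. A box contains boundedly many points of one chain, since $\Delta$ oscillates by at most $1$ on it. So each chain visits at least $cT$ of these boxes up to time $m(x)$. A maximal family of chains no two of which visit a common box therefore has bounded size. By \eqref{short}, chains visiting a common box start at $d_1$-distance at most $C\theta^\kappa R$. Summing over dyadic $T\le J$ proves the claim.

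\step3 \textit{We have $\diam h(\sigma)\le R$.}

Use the sign $-$, for which the claim applies. Let $\sigma'$ be a component of the relatively open set $\{m>J\}\subset\sigma$. The connected set $\psi_-^J(\sigma')$ lies in $B(o,CRe^{2\eta J})$, and $\Delta\le-c_0J$ on it. Cover it by unit balls centred on it, which lie in boxes because $r\geq1$. Its image under $h$ then has diameter at most $CR^Ne^{2\eta NJ-c_0J}$, which is at most $1$ for $C_1$ large. By \eqref{short}, $\diam h(\sigma')\le C\theta^\kappa R$.

Either $\sigma'=\sigma$, or the closure of $\sigma'$ meets $\{m\le J\}$. So the connected set $h(\sigma)$ is covered by $C\log D$ sets of diameter $C\theta^\kappa R$. Since $\theta^\kappa\log D\to0$, the assertion holds for large $D$.

\step4 By Step 3 the claim applies to the sign $+$. Now $\rho_2(x_j)\geq e^{c_0j}$ because $r\geq1$, so $m\le J$ on all of $\sigma$. Hence $\diam\sigma\le C\theta^\kappa R\log D$, which contradicts Step 1 for large $D$. \qed

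\section{Compatible continua}\label{s3}

\subsection{The domain of a continuum}
Continua $\sigma\subset W_o$ and $\tau\subset V_o$ containing $o$ are \emph{compatible} if $\sigma\times\tau$ lies in a rectangle based at $o$. Let $A(\tau)$ be the union of all $\sigma$ compatible with $\tau$, and define $A(\sigma)\subset V_o$ in the same way.

Two rectangles $A_1\times B$ and $A_2\times B$ glue, by uniqueness of the maps $X_a$. Hence $A(\tau)$ is open and connected, and every continuum in it which contains $o$ is compatible with $\tau$. For $b\in\tau$, the map $Y_b$ is an injective holonomy on $A(\tau)$. Put
\[
r_\tau(a)=\epsilon/\diam X_a(\tau),\qquad r_\sigma(b)=\epsilon/\diam Y_b(\sigma).
\]
Composing $X_a$ with the maps of the rectangle (L) based at $a$ gives:
\begin{itemize}
\item[(E)] If $a\in A(\tau)$, then $B(a,2r_\tau(a))\subset A(\tau)$. On this ball $r_\tau\asymp r_\tau(a)$. For all $b\in\tau$, we have $|\Delta(\cdot,b)-\Delta(a,b)|\le\frac12$ on it, and $Y_b$ multiplies distances by $\asymp e^{\Delta(a,b)}$.
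\end{itemize}

\begin{lemma}\label{hull}
The set $K=W_o\setminus A(\tau)$ is nonempty, its components are unbounded, and $r_\tau\asymp d(\cdot,K)$ on $A(\tau)$.
\end{lemma}
\noindent\textit{Proof:} Given $a$, apply Proposition \ref{koebe} to $Y_b$, where $b\in\tau$ maximises $d(a,X_a(b))$. Together with (E), this gives the first and last assertions.

If $K$ had a bounded component, it would lie in a bounded open set $O$ with $\partial O\subset A(\tau)$. Take a continuum $\sigma\subset A(\tau)$ containing $o$ and $\partial O$, and put $\sigma'=\sigma\cup O$. For $b\in A(\sigma')$, the bounded open set $Y_b(O)$ has its boundary in $Y_b(\sigma)$. It therefore lies in every closed ball containing $Y_b(\sigma)$, so $r_{\sigma'}(b)\geq r_\sigma(b)/2$. By (E), $A(\sigma')$ is open and closed in $A(\sigma)$, and hence contains $\tau$. Thus $O\subset A(\tau)$, a contradiction. \qed

\subsection{Binary trees}
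In this subsection $K$ is a nonempty closed subset of a leaf $W$, and $\delta=d(\cdot,K)$.

\begin{lemma}\label{tree}
There is a constant $\lambda\in(0,\frac1{100})$ with the following property. Let $a\notin K$, and assume that every component of $K$ meeting $B(a,3\delta(a))$ has diameter greater than $2\delta(a)$. Then $a$ is the root of an infinite binary tree of paths such that:
\begin{itemize}
\item the $2^j$ vertices $v$ of depth $j$ have $\delta(v)=\lambda^j\delta(a)$ and are at least $\lambda^j\delta(a)$ apart;
\item the two edges leaving $v$ lie in $B(v,2\delta(v))\cap\{\delta\geq\lambda\delta(v)\}$.
\end{itemize}
\end{lemma}
\noindent\textit{Proof:} Scale so that $\delta(a)=1$, and take $z\in K$ with $d(a,z)=1$. Follow the Riemannian geodesic from $a$ to $z$ until it reaches $\partial B(z,\frac14)$. This segment stays a definite distance from the complement of $B(a,1)$, so $\delta>\lambda$ on it for a suitable constant $\lambda$.

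The spheres $\partial B(z,\frac34)$ and $\partial B(z,\frac14)$ are path connected and meet both the segment and $K$. In each, walk from the segment towards $K$ until $\delta=\lambda$. This gives two children at distance at least $\frac12$. Now iterate. The descendants of $v$ stay in $B(v,3\delta(v))$, which gives the separation. \qed

\medskip
Consider such trees with roots $a$ for which the balls $B(a,\delta(a)/10)$ are disjoint. Let $h$ be an injective holonomy on $W\setminus K$ which maps the roots into a ball $B(y,\Lambda)$. Put $\delta'=e^\Delta\delta$ and $\beta_j=2^{-j/(2N)}$. Call a vertex \emph{tame} if each of its proper ancestors $u$ satisfies $\delta'(u)<\beta_i\Lambda$, where $i$ is the depth of $u$.

\begin{lemma}\label{count}
Along each edge, $\delta'$ changes by a bounded factor. The branch leading to a tame vertex is mapped into $B(y,C\Lambda)$. For $\theta>0$, at most $C_\theta2^{j/2}$ tame vertices of depth $j$ satisfy $\delta'\geq\theta\beta_j\Lambda$.
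\end{lemma}
\noindent\textit{Proof:} By Proposition \ref{koebe}, the estimates of (B) for $\Delta$ and for distances hold on every ball $B(x,c\delta(x))$. An edge leaving $u$ is covered by boundedly many such balls. So $\delta'\asymp\delta'(u)$ on it, and its image has diameter at most $C\delta'(u)$. As $\sum\beta_i<\infty$, the first two assertions follow.

The balls $B(v,c\delta(v))$ about all vertices of depth $j$ have bounded overlap. Indeed, if two of them meet, their roots have comparable $\delta$ and lie within $C\delta$ of each other. By injectivity their images also have bounded overlap. For the vertices being counted, each image contains a ball of radius $c\theta\beta_j\Lambda$ centred in $B(y,C\Lambda)$. Now use \eqref{doubling}. \qed

\subsection{Near-collisions}
Let $\sigma,\tau$ be compatible, and take $K=W_o\setminus A(\tau)$. Choose a maximal set of points $a\in\sigma$, called \emph{roots}, for which the balls $B(a,\delta(a)/10)$ are disjoint. The balls $B(a,\delta(a)/4)$ cover $\sigma$. Let $L_\sigma$ be the number of roots, and define $L_\tau$ symmetrically.

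\begin{proposition}\label{collide}
For at least $L_\sigma/2$ roots $a$ there is $b\in\tau$ with
\begin{equation}\label{fat}
e^{\Delta(a,b)}r_\tau(a)r_\sigma(b)\geq c.
\end{equation}
\end{proposition}
\noindent\textit{Proof:} By Lemmas \ref{hull} and \ref{tree} we can grow a tree from each root. Stop each branch at its first vertex $v$, of depth $j$ say, for which
\[
e^{\Delta(v,b)}\delta(v)r_\sigma(b)\geq\beta_j\quad\text{for some }b\in\tau.
\]
Up to and including this vertex, the branch consists of vertices which are tame for every $Y_b$, $b\in\tau$, with $y=b$ and $\Lambda=1/r_\sigma(b)$. Let $v$ be one of them, and let $\sigma'$ be the union of $\sigma$ and the branch leading to $v$. Lemma \ref{count} gives $r_{\sigma'}\geq c_1r_\sigma$ on $\tau$, for a constant $c_1\le1$.

Fix a cover of $\tau$ by $CL_\tau$ balls $B(b_i,c_1r_\sigma(b_i))$ with $b_i\in\tau$. By (E) applied to $\sigma'$, the function $\Delta(v,\cdot)$ oscillates by at most $1$ on each ball. As $\Delta(v,o)=0$, we conclude that $\diam X_v(\tau)$ is bounded independently of $v$. But $r_\tau\asymp\delta$ tends to $0$ along a branch. So every branch stops, and $\sum2^{-j}=1$, summed over the stopping vertices of any one tree.

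A stopping vertex of depth $j$ satisfies $e^{\Delta(v,b_i)}\delta(v)r_\sigma(b_i)\geq c\beta_j$ for some $i$. By Lemma \ref{count}, all the trees together have at most $C2^{j/2}L_\tau$ such vertices. Therefore
\[
\#\{\text{roots whose tree has no stop at depth}<j_0\}\le C2^{-j_0/2}L_\tau .
\]
Taking $j_0=0$ gives $L_\sigma\le CL_\tau$. By symmetry $L_\tau\le CL_\sigma$. So for a large constant $j_0$, at least half of the trees have a stop at depth less than $j_0$. Their roots satisfy \eqref{fat}, by the first assertion of Lemma \ref{count}. \qed

\section{Random continua and poles}\label{s4}

For each integer $k\geq0$ choose a maximal $e^{-k}$-separated subset of the leaf under consideration. The closed balls of radius $e^{-k}$ about its points are the \emph{cells of level $k$}. We write $y_Q$ for the centre of a cell $Q$. For a random set $\sigma$, let $P_\sigma(Q)$ be the probability that $\sigma$ meets $Q$. Throughout, $p>1$ and $1/p+1/q=1$.

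A continuous function on an open set is \emph{monotone} if its maximum and minimum over each compact subset are attained on the boundary of that subset.

\begin{definition}
The unstable, or stable, foliation has \emph{property $(P_p)$} if there are $\gamma,C>0$ such that
\[
\osc_{\overline B(x,1)}f\le Ce^{-\gamma k}\Big(\sum_{Q\subset B(x,2)\text{ of level }k}(\osc_Qf)^p\Big)^{1/p}
\]
for all $x\in M$, all choices of cells, all $k\geq1$ and all monotone $f$ on $B(x,2)$.
\end{definition}

\subsection{Random paths}

\begin{lemma}\label{paths}
Let $O$ be a connected open subset of a leaf of a foliation with $(P_p)$. Let $x,y\in O$ and $\rho>0$. For every $L\geq1$, each of the following can be achieved by a random path $\sigma$ from $x$ to $y$ which takes finitely many values:
\begin{itemize}
\item[(a)] $\sum P_\sigma(Q)^q\le CL$, summed over the cells of level $\le L$;
\item[(b)] $\sum P_\sigma(Q)^q\le C$, summed over the cells of level $\le L$ which miss $B(x,\rho)\cup B(y,\rho)$.
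\end{itemize}
The paths lie in a compact subset of $O$. This subset and $C$ do not depend on $L$.
\end{lemma}
\noindent\textit{Proof:} For a nonnegative weight $\omega$ on cells, write $\|\omega\|$ for its $\ell^p$-norm, and $\|\omega\|_S$ for the norm over the cells meeting $S$. A \emph{string} is a sequence of cells of one level in which consecutive cells intersect.

\step1 \textit{Let $\omega$ be a weight of level $m$, and let $z,z'\in B(o,5)$. Then some string of cells meeting $\overline B(o,20)$ joins $z$ to $z'$ and has total weight at most $\Phi(z)+\Phi(z')$, where}
\[
\Phi(z)=C\sum_{j=0}^me^{-\gamma(m-j)}\|\omega\|_{B(z,Ce^{-j})}.
\]
Assign to each cell meeting $\overline B(o,20)$ the least weight of such a string from $z$ to it. Interpolate by a partition of unity to get a continuous function $u$ on $\overline B(o,20)$. Its oscillation on a cell is at most $C$ times the total weight within distance $Ce^{-m}$ of that cell. It suffices to bound $u(z')-u(z)$.

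We apply Lebesgue's straightening. For each rational $t$ in turn, replace the function by $t$ on all components of $\{u\neq t\}$ which miss $\partial B(o,20)\cup\{z,z'\}$. This never increases the oscillation on a connected set. So a subsequence converges uniformly to a function $f$, which is monotone off $\{z,z'\}$ and equals $u$ at $z$ and $z'$.

Cover $B(o,5)$ by the balls of radius $Ce^{-m}$ about $z$ and $z'$ and, for each $j<m$, by boundedly many balls of radius $e^{-j}$ which lie within $Ce^{-j}$ of $\{z,z'\}$ and whose doubles miss $\{z,z'\}$. Apply $(P_p)$, rescaled by the flow, to $f$ on each of the latter balls, and add up the oscillations. This proves the assertion.

Clearly $\Phi(z)\le C\|\omega\|_{B(z,C)}$. A unit ball contains the centres of $ce^{m/2}$ disjoint balls of radius $Ce^{-m/2}$. Choosing the lightest, we find in every unit ball a point $z$ with
\begin{equation}\label{light}
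\Phi(z)\le\theta_m\|\omega\|_{B(z,C)},\qquad\text{where }\theta_m\to0\text{ as }m\to\infty.
\end{equation}

\step2 Let $\nu$ be a weight on the cells of level $\le L$, and $\nu_j$ its part of level $j$. Fix a large constant $C_1$, then a large $m$, and put $k_i=k_0+im$. Here $k_0$ is chosen so that some string of level $k_0$ joins $x$ to $y$ and has its closed $C_1e^{-k_0}$-neighbourhood in $O$.

For $Q$ of level $k_i$, let $v_i(Q)$ be the total $\nu$-weight of the cells with level in $[k_i,k_{i+1})$ and within distance $C_1e^{-k_i}$ of $Q$. Put $\omega_i=0$ for $k_i>L$, and define downwards
\[
\omega_i(Q)=v_i(Q)+2\theta_m\|\omega_{i+1}\|_{B(y_Q,C_1e^{-k_i})}.
\]
For $m$ large we have $\|\omega_i\|\le\|v_i\|+\frac12\|\omega_{i+1}\|$.

Given a string of level $k_i$ from $x$ to $y$, choose in each of its cells a point satisfying the rescaled form of \eqref{light} for $\omega_{i+1}$. Join $x$, these points and $y$ in order, using Step 1. This gives a string of level $k_{i+1}$. If $T_i$ is the $\omega_i$-weight of the $i$-th string and $t_i$ is its $v_i$-weight, then
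\[
T_{i+1}+t_i\le T_i+C\|\omega_{i+1}\|_{B(x,C_1e^{-k_i})\cup B(y,C_1e^{-k_i})}.
\]
Take a path from $x$ to $y$ inside the first string of level greater than $L$. It stays within $C_1e^{-k_i}$ of the $i$-th string for all $i$. So the total $\nu$-weight of the cells it meets is at most
\[
C\|\nu\|+\sum_it_i\le C\sum_j\|\nu_j\|\le CL^{1/q}\|\nu\|.
\]
If $\nu$ vanishes on the cells meeting $B(x,\rho)\cup B(y,\rho)$, only boundedly many of the terms at $x$ and $y$ are nonzero. The bound then improves to $C\|\nu\|$.

Each path has an indicator vector on the finitely many relevant cells. Since $\nu$ was arbitrary, the Hahn--Banach theorem gives a convex combination of these vectors with $\ell^q$-norm at most $CL^{1/q}$, respectively $C$. \qed

\subsection{Thin continua}
A random continuum $\tau\subset V_o$ is \emph{$(p,\rho)$-thin} if it contains $o$, its diameter lies between two positive constants, and $\sum P_\tau(Q)^p<\infty$, summed over the cells of all levels which miss $B(o,\rho)$.

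In this subsection $\tau$ is $(p,\rho)$-thin, the unstable foliation has $(P_p)$, and $\Omega=B^u(o,\epsilon/\rho)$.

\begin{lemma}\label{survive}
Let $O\subset\Omega$ be connected and open, and let $x,y\in O$. Almost surely, $x$ and $y$ are joined by a path in $A(\tau)\cap O$.
\end{lemma}
\noindent\textit{Proof:} Here constants may depend on all the data except a large integer $L$. By Lemma \ref{paths}(a) there is a random path $\sigma$, independent of $\tau$, which runs from $o$ to $x$ in $\Omega$ and then to $y$ in $O$, with $\sum P_\sigma(Q)^q\le CL$ over the levels $\le L$. We show that the probability that $\sigma$ leaves $A(\tau)$ tends to $0$ as $L\to\infty$.

\step1 Suppose that $\sigma$ leaves $A(\tau)$. Let $\sigma'$ be its initial segment up to the first point where $r_\tau=4e^{-L}$. By Lemma \ref{hull} we have $r_\tau\le C$ on $\sigma'$, $\diam\sigma'\geq c$, $r_{\sigma'}\le C$ on $\tau$, and $L_{\sigma'}\geq cL$.

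Let $(a,b)\in\sigma'\times\tau$ satisfy \eqref{fat} for $\sigma'$ and $\tau$. Let $Q\ni a$ and $Q'\ni b$ be cells of the lowest levels for which $\rad Q\le r_\tau(a)/4$ and $\rad Q'\le r_{\sigma'}(b)/4$. We then say that $(\sigma,\tau)$ \emph{links} $(Q,Q')$. By (E), $\diam Y_b(\sigma')\geq ce^{\Delta(a,b)}r_\tau(a)$. Hence
\begin{equation}\label{linked}
\rad Q\asymp r_\tau(a),\qquad\rad Q'\asymp r_{\sigma'}(b),\qquad e^{\Delta(a,b)}\rad Q\,\rad Q'\asymp1.
\end{equation}
By Proposition \ref{collide}, at least $cL$ pairs are linked. The level of $Q$ is at most $L$. By (L), $r_{\sigma'}\geq c$ on $B^s(o,3\rho)$, so only boundedly many cells $Q'$ meeting $B^s(o,\rho)$ can ever occur.

\step2 \textit{For fixed $\tau$ and $Q'$, at most $C$ cells $Q$ are linked to $Q'$ by some value of $\sigma$.}

Fix $b_0\in\tau\cap Q'$, and choose $\sigma,a,b$ for each such $Q$. By (E) and \eqref{linked}, the image of $B(a,r_\tau(a))$ under $Y_{b_0}$ contains a ball of radius $c/\rad Q'$ centred within $C/\rad Q'$ of $b_0$. The balls $B(a,r_\tau(a))$ have bounded overlap as $Q$ varies, and $Y_{b_0}$ is injective on $A(\tau)$. Now use \eqref{doubling}.

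\step3 \textit{For fixed $\sigma$ and $Q$, at most $C$ cells $Q'$ are linked to $Q$ by some value of $\tau$.}

Choose $\tau,\sigma',a,b$ for each of finitely many such $Q'$. Let $\sigma_0$ be the shortest of these initial segments $\sigma'$, and fix $a_0\in\sigma_0\cap Q$. Each ball $B(b,r_{\sigma'}(b))$ lies in $A(\sigma')\subset A(\sigma_0)$, where $X_{a_0}$ is injective. Its image contains a ball of radius $c/\rad Q$ centred within $C/\rad Q$ of $a_0$.

On $B(b,r_{\sigma'}(b))$ we have $e^{\Delta(a_0,\cdot)}\asymp1/(\rad Q\,\rad Q')$. So two of these balls can meet only if their radii are comparable. They thus have bounded overlap as $Q'$ varies, and we conclude as before.

\step4 Let $F(Q,Q')$ be the probability that $\tau$, with some value of $\sigma$, links $(Q,Q')$. Let $G(Q,Q')$ be the probability that $\sigma$, with some value of $\tau$, does so. These events are projections of Borel sets, and hence measurable. Steps 2 and 3 give
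\[
\sum_QF(Q,Q')\le CP_\tau(Q'),\qquad\sum_{Q'}G(Q,Q')\le CP_\sigma(Q).
\]
By independence and H\"older's inequality, the expected number of linked pairs is at most
\[
\sum FG\le\Big(\sum F^p\Big)^{1/p}\Big(\sum G^q\Big)^{1/q}\le CL^{1/q}.
\]
By Step 1, $\sigma$ leaves $A(\tau)$ with probability at most $CL^{1/q-1}$. \qed

\medskip
A holonomy defined on a punctured neighbourhood of $z$ has a \emph{pole} at $z$ if it is unbounded near $z$.

\begin{proposition}\label{pole}
Almost surely, for every $b\in\tau$, the map $Y_b$ extends from $A(\tau)\cap\Omega$ to an injective holonomy which is defined on $\Omega$ except for at most one pole.
\end{proposition}
\noindent\textit{Proof:} Apply Lemma \ref{survive} to a countable base of balls and a countable dense set of points. Almost surely,
\begin{equation}\label{dense}
A(\tau)\cap O\text{ is connected and dense in }O\text{, for every connected open }O\subset\Omega.
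\end{equation}

\step1 Call $b\in V_o$ \emph{bad} if the germ of $Y_b$ at $o$ extends to a holonomy $h$ on a connected open set $E\subset\Omega$, such that $h(E)$ is bounded and the width is unbounded near some $z\in\Omega$. We claim that almost surely $\tau$ has no bad point.

Let $b$ be bad. For $b'$ in some neighbourhood of $b$, the map $g_{bb'}$ is defined near $\overline{h(E)}$. Almost surely \eqref{dense} holds and $z\in A(\tau)$. If such a $\tau$ contained such a $b'$, then $g_{bb'}\circ h=Y_{b'}$ on the connected set $E\cap A(\tau)$. So $h$ would agree near $z$ with the holonomy $g_{bb'}^{-1}\circ Y_{b'}$, whose width is bounded there. Hence $\tau$ almost surely misses this neighbourhood. Countably many such neighbourhoods cover the bad points, which proves the claim.

\step2 Fix $\tau$ satisfying \eqref{dense} and having no bad point, and let $b\in\tau\setminus\{o\}$. By density there is a largest open set $U\subset\Omega$ to which $Y_b$ extends as a holonomy $h$. This local homeomorphism is injective on a dense open set, so it is injective. Put $Z=\Omega\setminus U$, and suppose $z\in Z$.

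For $x\in U$ near $z$ we have $r(x)\le d(x,z)$, since otherwise (B) and \eqref{dense} would extend $h$ over $z$. So the width tends to infinity at $z$. As $b$ is not bad, $h$ is unbounded on every path in $U$ converging to a point of $Z$. By \eqref{dense}, every point of $Z$ is the limit of such a path.

Let $K=W_o\setminus U$. Suppose that the components of $K$ meeting some neighbourhood of $z$ have diameters bounded below. Then Lemma \ref{tree} gives a tree rooted near $z$ whose branches converge to points of $Z$. Apply Lemma \ref{count} with $\Lambda$ large. A first vertex on a branch with $\delta'\geq\beta_j\Lambda$ has large depth $j$, and there are at most $C2^{j/2}$ such vertices of depth $j$. Since $\sum2^{-j/2}$ converges, some branch has none. That branch has bounded image, a contradiction. So $Z$ has arbitrarily small compact components arbitrarily near $z$.

\step3 Enclose such a component in a small connected open set $D$, with $\overline D\subset\Omega$, whose boundary is a connected closed hypersurface in $U$. By the Jordan--Brouwer theorem, $h$ maps the two sides of $\partial D$ into different components of the complement of $h(\partial D)$. The set $D\cap U$ is connected and has unbounded image. So the connected set $U\setminus\overline D$ is mapped into the bounded component, and therefore $Z\subset D$. As $D$ is arbitrarily small, $Z=\{z\}$. \qed

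\subsection{Behaviour near a pole}

\begin{lemma}\label{inv}
Let $h$ be an injective holonomy on $B(z,4\Lambda)\setminus\{z\}$ with a pole at $z$, and let $x,y\in B(z,\Lambda)\setminus\{z\}$. Then, uniformly in $h$ and $\Lambda$:
\begin{itemize}
\item[(a)] $r(x)\asymp d(x,z)$;
\item[(b)] the image of $B(z,4\Lambda)\setminus B(z,d(x,z))$ has diameter at most $Cr'(x)$;
\item[(c)] $r'(y)/r'(x)\to0$ as $d(y,z)/d(x,z)\to\infty$.
\end{itemize}
\end{lemma}
\noindent\textit{Proof:} Part (a) follows from Proposition \ref{koebe} and (B). So the sphere about $z$ through $x$ is covered by boundedly many boxes, and its image has diameter at most $Cr'(x)$. As in Step 3 above, the outside of this sphere is mapped to the inside of its image. This gives (b).

It follows that $r'(y)\le Cr'(x)$ whenever $d(y,z)\geq d(x,z)$. If moreover $r'(y)\geq\theta r'(x)$, then $r'\geq c\theta r'(x)$ on all dyadic annuli between $x$ and $y$. Their images contain disjoint balls of radius $c\theta r'(x)$. By (b) there are at most $C\theta^{-N}$ of them, which proves (c). \qed

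\section{Both foliations have property $(P_2)$}\label{s5}

\begin{lemma}\label{dich}
If a foliation does not have $(P_p)$, then some entire leaf carries a nonconstant monotone function $f$ such that, for every bounded set $S$,
\begin{equation}\label{energy}
\sup_k\sum_{Q\subset S\text{ of level }k}(\osc_Qf)^p<\infty.
\end{equation}
\end{lemma}
\noindent\textit{Proof:} For $k\geq1$ and $R\geq2$, let $\kappa_k(R)>0$ be the infimum of
\[
\sum_{Q\subset B(x,R)\text{ of level }k}e^{-d(x,y_Q)}(\osc_Qf)^p
\]
over all $x$, all choices of cells, and all monotone $f$ on $B(x,R)$ with $\osc_{\overline B(x,1)}f=1$. It is nondecreasing in $R$. Let $\kappa_k\in(0,\infty]$ be its limit. If $Q$ has level $j$ and $f$ is monotone on $B(y_Q,Re^{-j})$, scaling gives
\begin{equation}\label{key}
\kappa_k(R)(\osc_Qf)^p\le\sum_{Q'}\exp(-e^jd(y_Q,y_{Q'}))(\osc_{Q'}f)^p,
\end{equation}
summed over the cells of level $j+k$ in that ball. For fixed $Q'$, the exponentials sum over $Q$ to at most a constant $C_0$.

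Suppose $\kappa_m(R)\geq2C_0$ for some $m,R$. Then the sum of $\osc^p$ over the cells in a ball at least doubles when we pass from level $j$ to level $j+m$ and enlarge the radius by $Re^{-j}$. Iterating from a large $j$ gives $(P_p)$. So $\kappa_k\le2C_0$ for all $k$.

There are therefore arbitrarily large $k$ with $\kappa_k\le C\kappa_i$ for all $i\le k$: take any $k$ if $\inf\kappa_i>0$, and take successive minima otherwise. For such $k$, choose $R_k\geq k$ with $\kappa_i(R_k)\geq\kappa_i/2$ for all $i\le k$. Choose an admissible $f_k$ on a ball $B(x_k,3R_k)$ whose sum is at most $2\kappa_k$. Let $\mu_k$ be the measure with mass $\kappa_k^{-1}(\osc_{Q'}f_k)^p$ at $y_{Q'}$, for each $Q'$ in that sum. Then $\int e^{-d(x_k,\cdot)}d\mu_k\le2$. For $Q\subset B(x_k,R_k)$ of level $1\le j<k$, inequality \eqref{key} gives
\begin{equation}\label{key2}
(\osc_Qf_k)^p\le C\int\exp(-e^jd(y_Q,\cdot))\,d\mu_k .
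\end{equation}
Summing, we see that $\sum(\osc_Qf_k)^p\le C_\rho$ over the cells of any one such level in $B(x_k,\rho)$.

Next let $y\in B(x_k,\rho)$ and $\omega=\osc_{B(y,e^{-l})}f_k$. Let $s\geq2$ with $l+s<k$. By monotonicity, for each $1\le j\le l$ some cell $Q_j$ of level $j+s$ meeting $\partial B(y,e^{-j})$ has oscillation at least $ce^{-Ns}\omega$. Any point is at distance at least $e^{-j}/4$ from $y_{Q_j}$ for all but boundedly many $j$. Summing \eqref{key2} over the $Q_j$ gives
\[
\omega^p\le C_\rho e^{Nps}\big(1/l+\exp(-e^s/8)\big).
\]
This is small if first $s$ and then $l$ is large. So the $f_k$ are equicontinuous on balls of fixed radius.

Normalise $f_k(x_k)=0$ and pass to a subsequence with $x_k\to x$. By (L), the $f_k$ pull back under uniformly bi-Lipschitz holonomies to balls exhausting the leaf of $x$. A subsequence converges locally uniformly, and the limit has the required properties. \qed

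\begin{proposition}\label{P2}
The stable and the unstable foliation both have $(P_2)$.
\end{proposition}
\noindent\textit{Proof:} The oscillation of a monotone function on $\partial B(x,s)$, for $s\geq1$, is at least its oscillation on $\overline B(x,1)$. Using $ce^k$ such spheres we get $\sum_Q\osc_Qf\geq ce^k\osc_{\overline B(x,1)}f$. By H\"older's inequality and \eqref{doubling}, both foliations have $(P_p)$ when $q>N$.

It therefore suffices to show the following: if both have $(P_p)$, and $p<\tilde p\le2$ with $1/p-1/\tilde p\le1/N$, then both have $(P_{\tilde p})$. Suppose that the unstable one, say, does not. Let $f:W\to\R$ be given by Lemma \ref{dich} for $\tilde p$. We will find continua with distinct values of $f$ which approach a common point.

Fix a large integer $I$, depending only on the flow and specified in Step 4. Then fix a much larger integer $m$.

\step1 Call a cell $Q$ of level $j$ \emph{good} if $\omega=\osc_Qf>0$ and $\sum(\osc_{Q'}f)^{\tilde p}\le e^{m/2}\omega^{\tilde p}$. The sum is over the \emph{children} of $Q$, meaning the cells of level $j+m$ which meet $B(y_Q,3e^{-j})$. \textit{There are arbitrarily large families of good cells of a common level $j$ with centres at least $e^{-j}$ apart.}

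Indeed, by monotonicity, a fixed annulus contains for each large $l$ at least $ce^l$ cells of level $l$ which are $100e^{-l}$ apart and have oscillation at least $ce^{-Nl}$. Start from one of them and pass repeatedly to the set of all children. As long as no good cell appears, the sum of $\osc^{\tilde p}$ grows by a factor $ce^{m/2}\geq2$ in each generation. By \eqref{energy}, a good cell appears within $Cl$ generations. It lies within $10e^{-l}$ of the starting cell. So at least $ce^l/l$ of these good cells have the same level.

\step2 Scale a good cell by the flow so that it becomes $\overline B(o,1)$, and transport $f$ accordingly. Let $t_1,\dots,t_I$ divide the interval $f(\overline B(o,1))$ into equal parts. Each sphere $\partial B(o,s)$ with $1\le s\le2$ meets the boundary of $\{f>t_i\}$. This gives $ce^m$ boundary points which are $10e^{-m}$ apart. By goodness, the oscillation of $f$ on the $e^{-m}$-ball about such a point is at least $\omega/(4I)$ for at most $C_Ie^{m/2}$ of them. Hence there are $x_1,\dots,x_I\in\overline B(o,2)$ such that $f$ is nonconstant on every neighbourhood of $x_i$, and the sets $f(B(x_i,e^{-m}))$ are pairwise disjoint.

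By Step 1 and compactness of $M$, there are two such configurations $(o,x_i)$ and $(o',x_i')$ which are as close as we like in $M$. They lie in the same leaf, refer to the same function $f$, and satisfy $d(o,o')\geq1$. So there are $b\in V_o$ near $o$ and a small $s$ such that $\phi^sb$ is near $o'$ in $W_{o'}=W_o$. We have $b\neq o$. Otherwise $s\neq0$, and $\phi^{-|s|}$ would be a contraction of $W_o$, giving a closed orbit of arbitrarily small period.

Put $F=f\circ\phi^s:W_b\to\R$. The point $\phi^sY_b(x_i)$ is near $x_i'$. So there are small closed balls $B_i$ about the $x_i$ such that \emph{the compact sets $F(Y_b(B_i))$ are pairwise disjoint}. These data are now fixed. Put $\Omega=B^s(o,\epsilon/4)$.

\step3 \textit{For each $i$ and each large $R$ there is $a_i\in\partial B^u(o,R)$ with the following properties. The germ of $X_{a_i}$ at $o$ extends injectively to $\Omega$ with at most one pole, which is not $b$. The point $y_i=\phi^{\Delta(a_i,b)}X_{a_i}(b)\in W_b$ satisfies $F(y_i)\in F(Y_b(B_i))$.}

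Choose $t_-<t_+$ in the interior of $f(B_i)$. By monotonicity, the components of $\{f<t_-\}$ and $\{f>t_+\}$ are unbounded. Identify $W_o$ smoothly with $\R^n$. There is then a smooth map of a square into $W_o$ with bottom side in the interior of $B_i$, top side outside $B(o,2R)$, and vertical sides in $\{f<t_-\}$ and $\{f>t_+\}$. Let $\Sigma$ be its image.

Choose independently and uniformly a vector $v$ in a small ball of $\R^n$ and a number $t\in[t_-,t_+]$. Put $\Xi=(\Sigma+v)\cap\{f=t\}$. This set contains a continuum $\sigma_0$ joining $B_i$ to a point $a_i\in\partial B(o,R)$. The relevant cells of level $k$ have Euclidean diameter at most $Ce^{-2k}$. \emph{Since $n\geq3$}, we get
\[
P_\Xi(Q)\le Ce^{-2k}\osc_Qf,
\]
where in this step $C$ may depend on everything but $Q$ and $k$. By \eqref{energy} and H\"older's inequality, the $\ell^p$-norm of $P_\Xi$ at level $k$ is at most $Ce^{-k}$.

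So the component $\sigma$ of $\overline B(o,3)\cup\Xi$ containing $o$ is $(p,4)$-thin. Apply Lemma \ref{survive} and Proposition \ref{pole} to the reversed flow. Almost surely $b\in A(\sigma)$, and $X_{a_i}$ extends as stated. In particular $Y_b$ is a holonomy near $\sigma$, and $y_i=Y_b(a_i)$.

Locally, $Y_b$ is one of countably many holonomies which do not depend on $(v,t)$, namely the continuations of its germ at $o$ along chains of balls from a countable base. Each such $h$ is locally bi-Lipschitz, so $F\circ h$ satisfies \eqref{energy} on compact subsets of its domain. Consider the sum of $\osc_Q(F\circ h)$ over the cells of level $k$ in such a subset which meet $\Xi$. Its expectation is at most
\[
Ce^{-2k}\sum_Q\osc_Qf\cdot\osc_Q(F\circ h)\le Ce^{-2k},
\]
because $\tilde p\le2$. Hence almost surely $F(Y_b(\sigma_0))$ has measure zero. Being connected, it is a point, which proves the assertion.

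\step4 Let $R\to\infty$. The width of $X_{a_i}$ at $o$ is $R$. By Proposition \ref{koebe} and Lemma \ref{inv}(a), it has a pole $z_i$ with $d(o,z_i)\asymp1/R$. The three parts of Lemma \ref{inv} now show that:
\begin{itemize}
\item the width $d(b,y_i)$ of $X_{a_i}$ at $b$ stays bounded;
\item $X_{a_i}$ maps the annulus $S_i=B(z_i,\epsilon/8)\setminus B(z_i,d(o,z_i))$ into $B^s(a_i,C_2/R)$, where $C_2$ depends only on the flow;
\item $Re^{\Delta(a_i,b)}\to0$.
\end{itemize}
We take $I$ so large that, by \eqref{doubling}, two of the points $a_i$ are at distance less than $\epsilon R/C_2$. Along a sequence $R\to\infty$ we may assume that they are $a_1$ and $a_2$.

Let $X^1,Y^1$ be the maps of the rectangle (L) based at $a_1$. Join $o$ to $b$ by a path in $S_1$ avoiding $z_2$. Along this path the holonomies $X_{a_2}$ and $X^1_{a_2}\circ X_{a_1}$ coincide, together with their time functions, because they do so at $o$. Thus
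\[
y_i=\phi^{\Delta(a_1,b)}Y^1(a_i,X_{a_1}(b))\qquad(i=1,2).
\]
It follows that $d(y_1,y_2)\le CRe^{\Delta(a_1,b)}\to0$. The points $y_1,y_2$ stay in a bounded set and $F$ is continuous, so $F(y_1)-F(y_2)\to0$. But these values lie in two fixed disjoint compact sets, a contradiction. \qed

\section{The sphere at infinity}\label{s6}

Let $\widehat W_x=W_x\cup\{\infty\}$ be the one-point compactification, which is an $n$-sphere.

\begin{proposition}\label{sphere}
Let $o\in M$ and $b\in V_o\setminus\{o\}$. There is $z(b)\in W_o$, with $d(o,z(b))\asymp1/d(o,b)$, such that the germ of $Y_b$ extends to a holonomy on $W_o\setminus\{z(b)\}$. This extends further to a homeomorphism $\widehat W_o\to\widehat W_b$ taking $z(b)$ to $\infty$.
\end{proposition}
\noindent\textit{Proof:} By Proposition \ref{P2}, Section \ref{s4} applies with $p=q=2$. For small $\rho$, take the random paths from $o$ to $b$ in $V_o$ given by Lemma \ref{paths}(b), and stop them when they reach $\overline B(b,3\rho)$. Let $\tau$ be a subsequential limit in law, for the Hausdorff topology, as $L\to\infty$. Meeting an open set is an open condition, and each cell is covered by the interiors of boundedly many cells of its level. So $\tau$ is $(2,2\rho)$-thin.

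Proposition \ref{pole} gives $b_\rho\in\overline B(b,3\rho)$ such that $Y_{b_\rho}$ extends injectively to $B^u(o,\epsilon/(2\rho))$ with at most one pole $z_\rho$. For small $\rho$ the pole exists, by Proposition \ref{koebe}, and $d(o,z_\rho)\asymp1/d(o,b)$. Pass to a sequence $\rho\to0$ with $z_\rho\to z$.

Let $E\ni o$ be connected, open and relatively compact in $W_o\setminus\{z\}$. By Lemma \ref{inv}(a) and (B), the sets $Y_{b_\rho}(E)$ have bounded diameter. So for small $\rho$ the map $g_{b_\rho b}\circ Y_{b_\rho}$ is an injective holonomy on $E$ which extends the germ of $Y_b$. This defines $Y_b$ on $W_o\setminus\{z\}$. By Lemma \ref{inv}(c) for the maps $Y_{b_\rho}$, its function $r'$ tends to infinity at $z$.

For $x$ near $z$, the ball $B(Y_b(x),cr'(x))$ omits $b=Y_b(o)$, by (B) and injectivity. So $Y_b(x)\to\infty$ as $x\to z$. By Lemma \ref{inv}(b) and (c), $Y_b$ has a finite limit at infinity. This limit is not a value of $Y_b$, since $Y_b$ is open and injective. We obtain a continuous injection between $n$-spheres, which is a homeomorphism. \qed

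\medskip
\noindent\textit{Proof of Theorem \ref{main}:}

\step1 For nearby $x,y\in M$, write $y=\phi^tY(a,b)$ in the local rectangle based at $x$. Let $H_{xy}:\widehat W_x\to\widehat W_y$ be the homeomorphism extending $\phi^t\circ Y_b$. For three nearby points we have $H_{yy'}H_{xy}=H_{xy'}$, since both sides are holonomies off a finite set and agree near $x$.

We now work in $\widetilde M$, to which the leaves lift homeomorphically. As $\widetilde M$ is simply connected, there are an $n$-sphere $S$ and homeomorphisms $H_x:\widehat W_x\to S$ with $H_yH_{xy}=H_x$ for nearby $x,y$. There is also an action of $\Gamma$ on $S$ with $H_{\gamma x}\circ\gamma=\gamma\circ H_x$. Put
\[
x_+=H_x(x),\qquad x_-=H_x(\infty).
\]
Then $x_+$ is constant on weak stable leaves and $x_-$ is constant on weak unstable leaves. For $b\in V_x$, composing along a path in $V_x$ shows that $H_b^{-1}H_x$ extends $Y_b$. So $b_-=H_x(z(b))$ for $b\neq x$. Since $z(b)\to\infty$ as $b\to x$, local product coordinates show that $x_\pm$ depend continuously on $x$. Moreover:
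\begin{itemize}
\item[(i)] $a\mapsto a_+=H_x(a)$ is a homeomorphism $W_x\to S\setminus\{x_-\}$;
\item[(ii)] $b\mapsto b_-$ is a homeomorphism $V_x\to S\setminus\{x_+\}$.
\end{itemize}
The map in (ii) is injective because the homeomorphisms of Proposition \ref{sphere} do not preserve $\infty$. It tends to $x_+$ at infinity because $z(b)\to x$. So it extends to a continuous injection of spheres, which proves (ii).

The lifted flow has no closed orbit. Indeed, if $\phi^Tx=x$, then $\phi^T$ is the identity on $W_x$ by (i), so $T=0$.

\step2 Let $S^{(2)}$ be the space of pairs of distinct points of $S$, and let $\pi(x)=(x_-,x_+)$. Let $D_-,D_+\subset S$ be disjoint open discs, and suppose $\pi(x)\in D_-\times D_+$. In the coordinates (i) and (ii), the map $(b_-,a_+)\mapsto Y_b(a)$ is a continuous section of $\pi$ over $D_-\times D_+$. By invariance of domain, its saturation $U_x$ under the flow is open and homeomorphic to $D_-\times D_+\times\R$.

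The set $U_x$ consists of the points over $D_-\times D_+$ whose weak unstable leaf meets the weak stable leaf of $x$. If $y\in U_x$, then the weak stable leaf of $y$ meets $W_b$ for every $b\in V_x$ with $b_-\in D_-$. By (ii) it meets no other weak unstable leaf over $D_-$. Hence $U_y=U_x$.

So the sets $U_x$ partition $\pi^{-1}(D_-\times D_+)$, and $\pi$ induces a covering map from the space of orbits to $S^{(2)}$. The space $S^{(2)}$ is homotopy equivalent to $S^n$, so it is simply connected. The covering is therefore a homeomorphism, and $\pi$ is a principal $\R$-bundle.

\step3 The group $\Gamma$ acts properly discontinuously and cocompactly on the sphere bundle $\{(x,a):x\in\widetilde M,\ a\in W_x,\ d(x,a)=1\}$. Consider the equivariant continuous map $(x,a)\mapsto(x_-,x_+,a_+)$ to the triples of distinct points of $S$. It is bijective by Step 2, by (i), and because $\phi^t$ multiplies $d$ by $e^t$. Both spaces are manifolds of dimension $3n$, so it is a homeomorphism. By Bowditch's theorem, $\Gamma$ is hyperbolic and $S=\partial\Gamma$. \qed

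\medskip
\noindent\textit{Proof of Corollary \ref{c1}:} We have $\widetilde M\simeq\partial^2\Gamma\simeq S^n$, and a hyperbolic group with infinite boundary grows exponentially. Closed orbits in the class of $\gamma\in\Gamma$ come from solutions of $\gamma x=\phi^Tx$ with $T>0$. There are none if $\gamma$ has finite order, since the lifted flow has no closed orbit.

An element of infinite order has exactly two fixed points in $S$, one attracting and one repelling. So it preserves exactly two orbits, and on each $\gamma x=\phi^Tx$ with $T\neq0$. In the coordinate (i), $\gamma$ acts as $\phi^{-T}\gamma$, which multiplies $d$ by $e^{-T}$. Thus $T>0$ exactly for the orbit on which $x_+$ is the attracting point. \qed

\medskip
\noindent\textit{Proof of Corollary \ref{c2}:} We use Gromov's averaging argument \cite{Gr2}. Let $(M',\phi')$ be a second such flow. An isomorphism of fundamental groups gives an equivariant homeomorphism of boundaries, and hence of orbit spaces. By a partition of unity it lifts to a continuous equivariant map $u:\widetilde M\to\widetilde M'$. Write $u(\phi^tx)=\phi'^{\,\ell(x,t)}u(x)$.

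The map $u$ and the lifted flows are proper and $M$ is compact, so $|\ell(x,t)|\to\infty$ uniformly as $t\to\infty$. For large $t$ the sign of $\ell$ is therefore constant. It is positive on closed orbits, by the previous proof. For large $T$, move $u(x)$ along its orbit by $\frac1T\int_0^T\ell(x,t)\,dt$. The new map has derivative $\ell(x,T)/T>0$ along orbits, so it descends to an orbit equivalence. The converse is clear. \qed

\medskip
\noindent\textit{Proof of Corollary \ref{c3}:} We use \cite[Theorem 1]{A}. It states that the Reeb flow of $f\alpha_0$ has entropy at least $a/\max f$, provided that $\alpha_0$ has no contractible closed orbit and the following holds along a sequence $T\to\infty$. At least $ce^{aT}$ free homotopy classes contain only simple nondegenerate orbits of $\alpha_0$, and carry a nonzero class in cylindrical contact homology represented by orbits of action at most $T$.

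By Corollary \ref{c1}, no closed orbit is contractible, and each simple closed orbit is the only closed orbit in its class. It is hyperbolic, so it generates the homology of that class. The number of simple closed orbits of period at most $T$ has exponential growth rate $h_{top}(\phi)>0$ \cite{Bw}. So the hypothesis holds for every $0<a<h_{top}(\phi)$. \qed

\end{document}
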